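# Universality in the bulk of the spectrum for sample covariance matrices generated by random quantum circuits of polynomial depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complex sample covariance matrices $M_N=\frac1N YY^*$, where the $N\times p$ matrix $Y$ lists the output amplitudes of a Haar random brickwork circuit on $n=\log_2(Np)$ qubits. We prove that at depth $n^{C}$, with $C$ an absolute constant, the bulk eigenvalues have sine-process statistics at typical energies and their empirical spacing distribution converges to the GUE law. Thus the entanglement spectrum of a random circuit of polynomial size has Wigner–Dyson statistics, although $M_N$ depends on only $(\log N)^{O(1)}$ random parameters.

## 1 Introduction

### 1.1 Model and results

This paper deals with the local eigenvalue statistics of sample covariance matrices whose entries are functions of very few random variables.

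Place $n$ qubits on a line. One *period* of the brickwork circuit applies independent Haar distributed elements of $U(4)$ to the pairs $(1,2),(3,4),\dots$ and then to the pairs $(2,3),(4,5),\dots$. The *depth* is the number of periods. Let $\psi$ be the image of any deterministic unit vector $\psi_0$ under the circuit.

Divide the qubits in any way into two groups, with state spaces of dimensions $N\le p$. Arrange the coordinates of $\sqrt{Np}\,\psi$ in an $N\times p$ matrix $Y$, and set
$$M_N=\frac1N YY^*.$$
Then $M_N/p$ is the reduced density matrix of the smaller group, and its eigenvalues form the *entanglement spectrum*. We keep $\gamma=p/N$ fixed and let $n\to\infty$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $M_N$, and let
$$\rho(x)=\frac{\sqrt{(u_+-x)(x-u_-)}}{2\pi x},\qquad u_\pm=(1\pm\sqrt\gamma)^2,$$
be the Marčenko–Pastur density.

There is an absolute constant $C_*$ such that the following three theorems hold whenever the depth is at least $n^{C_*}$. In each of them, $I_0\subset(u_-,u_+)$ is a fixed compact interval of positive length.

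**Theorem 1.1.** *Let $u$ be uniform on $I_0$ and independent of the circuit. Then $\sum_i\delta_{N\rho(u)(\lambda_i-u)}$ converges in law to the determinantal process with kernel $K_{\sin}(x,y)=\frac{\sin\pi(x-y)}{\pi(x-y)}$.*

The universal law is already visible in the spectrum of a single circuit. Put $p_2(s)=\frac{d^2}{ds^2}\det(1-K_{\sin})_{L^2(0,s)}$.

**Theorem 1.2.** *For every $s\ge0$,*
$$\frac{\#\{i:\lambda_i\in I_0,\ N\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)\le s\}}{\#\{i:\lambda_i\in I_0\}}\longrightarrow\int_0^sp_2(w)\,dw\quad\text{in probability.}$$

**Theorem 1.3.** *With probability at least $1-e^{-n}$, every interval $I_1\subset I_0$ of length at least $n^{C_*}/N$ contains $(1+o(1))N\int_{I_1}\rho$ eigenvalues.*

*Remark 1.4.* Our exponent $C_*$ is very large, whereas numerical work suggests that linear depth is enough. We do not treat a single fixed energy or the spectral edges.

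*Remark 1.5.* The circuit enters the proof only through a stationarity property and through Proposition 2.2, which concerns spectral windows of width $n^{-O(1)}$. Sections 2–5 therefore give a general finite-scale criterion for sine statistics.

For independent entries, bulk universality was proved by Ben Arous and Péché [4] in the Gauss divisible case, following Johansson [20]. Péché [23] removed the Gaussian component by the method of [15]; see also [26, 16]. Later work has steadily reduced the randomness that is needed. Local laws are known for independent columns with dependent coordinates [21]. Bulk universality is known for random regular graphs [19, 22], and the sine processes have been characterized by loop equations [6]. The models treated in these papers contain at least of order $N$ random variables.

Wigner–Dyson statistics of the entanglement spectrum of random circuits were observed numerically by Chamon, Hamma and Mucciolo [9] and in [25, 10]. They are now a standard diagnostic of quantum chaos. To our knowledge no proof at polynomial depth has appeared. Circuits of polynomial depth match Haar moments of polynomial order [7, 11, 1], and the law of a single output probability is understood in total variation [24]. Such moments resolve spectral windows of width $n^{-O(1)}$, while the eigenvalue spacing is of order $2^{-n/2}$.

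### 1.2 The idea of the proof

Rotating $m$ of the gates by small Gaussian angles does not change the law of the circuit. In this sense the ensemble is exactly Gauss divisible, as in [23]. However, the Gaussian component has only $m=n^{O(1)}$ parameters. It is far from a Gaussian matrix with independent entries, and the parameter governing intrinsic freeness [3] is not small.

We argue by induction on the spectral scale, in the spirit of multiscale analysis [17]. The hypothesis is that the $m$ directions of perturbation, compressed to a spectral window, form a quantum expander and satisfy a few relations of free semicircular variables. We must recover these *operator norm* bounds on a smaller window without strengthening the hypothesis.

To do so we write the perturbation as $L+L^*$, where $L$ is a creation operator, as in free probability [28]. The resolvent then factors approximately into two geometric series, in $ML$ and in $L^*M$, with $M$ a deterministic matrix. The key estimate, Lemma 3.3, says that $(ML)^n$ moves every state out of *every* small subspace. It is related to the non-localization argument of [8] and to adversarial walks on expanders [14]. On a small subspace, therefore, only the first $O(n)$ terms of each series are seen. These are smooth in the spectral parameter, and the induction closes.

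When the window contains only polynomially many eigenvalues, we show that the covariance of the compressed perturbation approaches that of the GUE. A saddle point analysis then gives the sine kernel.

Section 2 states the induction. Section 3 studies one Gaussian perturbation, and Section 4 proves the inductive step. Section 5 proves the theorems. The initial estimate and the saddle point analysis are in the appendices.

Throughout, $n$ is large. An *exponent* denoted by $C$ is always absolute, while multiplicative constants may depend on all fixed parameters. An event holds with overwhelming probability (w.o.p.) if it fails with probability at most $e^{-n^3}$. Our individual estimates fail with probability at most $e^{-cn^4}$, and all quantities are $2^{Cn}$-Lipschitz in the spectral parameters. We use union bounds over nets without further comment.

## 2 A stationary family of Hermitian matrices

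### 2.1 The family

Let $m_*=n^{A_*}$, where the integer $A_*$ is fixed in Section 5. Cut the circuit into blocks $U_1,\dots,U_{m_*+1}$ of nearly equal depth. Let $\mathsf Z$ be the Pauli matrix $\mathrm{diag}(1,-1)$ on the first qubit. For $\theta\in\mathbb R^{m_*}$ put
$$\psi(\theta)=U_{m_*+1}e^{i\kappa\theta_{m_*}\mathsf Z}\,U_{m_*}\cdots e^{i\kappa\theta_1\mathsf Z}\,U_1\psi_0,$$
$$H(\theta)=\frac1\kappa\sqrt{\frac2{\mathcal N}}\begin{pmatrix}0&Y(\theta)\\Y(\theta)^*&0\end{pmatrix},\qquad \mathcal N=N+p.\tag{2.1}$$
Each inserted rotation can be absorbed into a Haar gate. Hence the family is *stationary*: $H(\theta+\cdot)$ has the law of $H(\cdot)$ for every $\theta$.

We write $H$, $H_b$, $H_{ab}$ for its value and partial derivatives at $0$. Put $G(z)=(H-z)^{-1}$ and $\langle\cdot\rangle=\mathcal N^{-1}\mathrm{Tr}$.

The positive eigenvalues of $H$ are a constant multiple of the $\sqrt{\lambda_i}$. Let $\mu$ be the Stieltjes transform of the limiting law that corresponds to $\rho$. Let $I$ be a compact interval in its positive bulk whose interior contains the image of $I_0$. All derivatives of $\mu$ are bounded for $\mathrm{Re}\,z$ near $I$. We fix the constant $\kappa$ so that $\mathrm{Im}\,\mu(E+i0)>2$ on $I$.

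A *pool* is a cyclic interval of $m$ indices in $\{1,\dots,m_*\}$. We fix a pool and a scale ratio $R$ with
$$R\ge n^{B_0},\qquad m\ge R^{A_0}.$$
The letter $P$ denotes any quantity bounded by $R^C$. The absolute constant $B_0$ is large compared with the exponents in all bounds $n^C$ in Sections 2–4. The absolute constant $A_0$ is so large that every $P$ is at most $m^{0.001}$. Set
$$\varepsilon=m^{-0.05},\qquad\varepsilon_1=m^{-0.12},\qquad\beta=m^{-0.2},\qquad\eta_0=m^{-10},\qquad r=A_*.$$

### 2.2 Good frames

A *frame* is a pair $(E,\eta)$ with $E\in I$ and $\mathcal N^{-1}\le\eta\le\eta_0$. To it we attach
$$W=|H-E-i\eta|^{-1/2},\quad D=\eta W^2,\quad K=\mathcal N\eta,\quad\tau=K^{-1}\mathrm{Tr},\quad\hat G(z)=W^{-1}G(z)W^{-1}.$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\tau$. We write $\|\cdot\|_{HS}$ for the unnormalized Hilbert–Schmidt norm and $\|\cdot\|$ for the operator norm. We have $0\le D=\mathrm{Im}\,\hat G(E+i\eta)\le1$ and
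$$\tau(D\hat G(z))=\langle G(z)\rangle,\qquad\hat G(z)D\hat G(w)=\eta\,\frac{\hat G(z)-\hat G(w)}{z-w}.\tag{2.2}$$
If $\|H\|\le C$, then
$$W^2\le C\int_\eta^1\mathrm{Im}\,G(E+iy)\,\frac{dy}y.\tag{2.3}$$

For a Hermitian matrix $A$, put $\hat A=\sqrt\eta\,W(A-c(A))W$, where the real number $c(A)$ is determined by $\tau(D\hat A)=0$. Let $x_b=\hat H_b$ for $b$ in the pool, and let $\mathsf C$ be the column operator $(m^{-1/2}x_b)_b$. Define
$$\Phi(B)=\frac1m\sum_bx_bBx_b,\qquad\Phi^\circ(B)=\Phi(B)-\tau(DB)D,$$
$$\Phi^+=\frac1m\sum_bx_b\otimes x_b,\qquad T(B)=\Big(\frac1m\,x_cBx_b\Big)_{b,c}.$$
Here $T(B)$ is an $m\times m$ block matrix. All of $\Phi^\circ$, $\Phi^+$ and $T$ would be small if the $H_b$ were independent GUE matrices. We have
$$\|\Phi(B)\|,\ \|T(B)\|\le\|\mathsf C\|^2\|B\|,\qquad\|\Phi(B)\|_1\le\tau(\Phi(1))\|B\|.$$
A change of centering replaces $x_b$ by $x_b+\delta_bD$ and changes $\mathsf C$ by at most $|\delta|/\sqrt m$. For $|\delta|\le\sqrt m$ and $\|B\|\le C$, it therefore changes $\Phi(B)$, $T(B)$, $\Phi^+$ and the operator $\Phi^\circ$ on $L^2(\tau)$ by at most
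$$C(1+\|\mathsf C\|)\,|\delta|/\sqrt m.\tag{2.4}$$

A *family* $(A_i)$ is either $(H_b)_b$ or a single matrix $H_{ab}/m$, with indices in the pool. For each family put
$$a(z)=\big(\tau(\hat G(z)\hat A_i)\big)_i,\qquad\Gamma=\big(\tau(\hat A_i\hat A_k)\big)_{i,k},$$
$$\Gamma(y,y')=\Big(\tau\big(\hat A_i\,\mathrm{Im}\,\hat G(E+iy)\,\hat A_k\,\mathrm{Im}\,\hat G(E+iy')\big)\Big)_{i,k}.$$
*Bessel's inequality* will mean $|(\tau(B\hat A_i))_i|\le\|\Gamma\|^{1/2}\|B\|_2$.

**Definition 2.1.** Let $j=\log_2(1/\eta)$. The frame $(E,\eta)$ is *good* if:

- **(G1)** $B=\eta^r\hat G^{(r)}(E+i\eta)$ satisfies $\|\Phi(B)\|,\ \|T(B)\|,\ |\tau(DB)|\le\varepsilon_1$.
- **(G2)** $\|\Phi^+\|\le\varepsilon$. As an operator on $L^2(\tau)$, $\Phi^\circ$ has norm at most $\varepsilon$ and has at most $jm^{0.01}$ singular values above $\beta$.
- **(G3)** Every family satisfies $\|\hat A_i\|\le m^{1/3}$, $|\eta\,a'(E+i\eta)|\le m^{0.2}$, and $\|\Gamma(y,y')\|_{HS}\le j\sqrt m$ for all $y,y'\in[\eta,1]$.

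The following initial estimate is proved in Appendix A.

**Proposition 2.2.** *If $C_*$ is large enough in terms of $A_*$, the following hold w.o.p.*

(a) *$\|\partial^\alpha H(\theta)\|\le C$ for $|\alpha|\le3$ and $|\theta|_1\le1$.*

(b) *All frames with $\eta_0^2\le\eta\le\eta_0$ are good.*

(c) *In each frame $(E,\eta_0)$, the quantities $\|\Phi^\circ(\hat G(z))\|$, $\|T(\hat G(z))\|$ and $|\langle G(z)\rangle-\mu(z)|$ are at most $\varepsilon_1$ for $|\mathrm{Re}\,z-E|\le\eta_0$ and $\eta_0/2\le\mathrm{Im}\,z\le3$.*

Sections 3 and 4 are devoted to the main step.

**Proposition 2.3.** *There is an absolute constant $C_1$ with the following property. Let $I'$ be a compact subset of the interior of $I$. With probability at least $1-e^{-n^2}$, all frames with $E\in I'$ and $\mathcal N\eta\ge R^{C_1}\sqrt m$ are good.*

### 2.3 Consequences of goodness

Call $(E,t)$ *regular* if $t\le\eta_0/m$, if (a) and (c) hold, and if all frames $(E',y)$ with $|E'-E|\le nt$ and $t\le y\le\eta_0$ are good.

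**Lemma 2.4.** *In a regular frame $(E,t)$, for $|\mathrm{Re}\,\omega-E|\le Ct$ and $t\le\mathrm{Im}\,\omega\le2$,*
$$\|\Phi^\circ(\hat G(\omega))\|+\|T(\hat G(\omega))\|+|\langle G(\omega)\rangle-\mu(\omega)|+t|\langle G(\omega)^2\rangle|\le n^C\varepsilon_1,\tag{2.5}$$
*and $|t\,a'(\omega)|\le n^Cm^{0.2}$. Moreover,*
$$\tau(D)\le Cn,\quad\|D\|_2\le C,\quad\Phi(1)\le CnD+n^C\varepsilon_1,\quad\|\Gamma\|_{HS}\le n^C\sqrt m.\tag{2.6}$$
*In particular $\tau(\Phi(1))=\mathrm{Tr}\,\Gamma/m\le n^C$.*

*Proof.* We use Taylor's formula in the following form. If $|v^rf^{(r)}(v)|\le b$ on $[y,\eta_0]$ and $\eta_0^i|f^{(i)}(\eta_0)|\le b$ for $i<r$, then
$$|f(y)|+y|f'(y)|\le Cnb.\tag{2.7}$$
The data at $\eta_0$ come from (c) and Cauchy's formula. Heights above $\eta_0$ are covered by (c) directly.

We first work on the line $\mathrm{Re}\,\omega=E$. By (G1), we can apply (2.7) to $\langle G\rangle-\mu$. This gives the last two bounds in (2.5), and also $y|\langle G(E+iy)^2\rangle|\le n^C\varepsilon_1$ for $t\le y\le\eta_0$. The bounds on $\tau(D)$, on $\|D\|_2^2=\mathrm{Im}\langle G\rangle$ and on $\Gamma$ follow from (2.3) and (G3), in every frame $(E,y)$.

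By Bessel's inequality, the vectors $(c(A_i))_i$ of two frames of height comparable to $y$, at distance $O(y)$, differ by at most $n^Cm^{1/4}\sqrt y$. Summing over dyadic heights gives the same bound for $(E,y')$ and $(E,y)$ whenever $y'\le y$.

Let $S$ be the supremum of $\|\mathsf C\|$ over the frames $(E,y)$, $t\le y\le\eta_0$. The matrix $D$ increases with the height of the frame. Hence $\Phi^\circ(\hat G(z))$ and $T(\hat G(z))$ in the frame $(E,y')$ arise from those in $(E,y)$ by a change of centering and multiplication on both sides by a contraction. By (2.4), (G1) and (2.7), they are bounded at every height above $y'$ by
$$b=n^C\big(\varepsilon_1+m^{-1/4}(1+S)\big).$$
Now (2.3) gives $\Phi(1)\le CnD+Cnb$. Since $\|\Phi(1)\|=\|\mathsf C\|^2$, we get $S^2\le Cn$. This proves (2.5) and (2.6).

At height $y\le\eta_0$, the vector $t\,a'(E+iy)$ equals $\sqrt{t/y}$ times the sum of the vector in (G3) for the frame $(E,y)$ and $y\langle G^2\rangle\delta$, where $|\delta|\le n^Cm^{1/4}$. This gives the bound on $a'$. Above $\eta_0$, Bessel's inequality in the frame $(E,\eta_0)$ gives the bound $\sqrt{t/\eta_0}\,n^Cm^{1/4}\le1$.

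For other $\omega$, apply these results in the frame $(\mathrm{Re}\,\omega,t)$, whose weight $W$ is comparable, and change the centering once more. ∎

## 3 A Gaussian perturbation with few parameters

In this section the circuit is fixed, $(E,t)$ is a regular frame with $K=\mathcal Nt\ge\sqrt m$, and $\eta=t/R$. We rename the quantities $\hat G$ and $a$ of this frame as $\hat G_0$ and $a_0$. Let $g$ be a standard Gaussian vector in $\mathbb R^m$, and put
$$X=m^{-1/2}\sum_bg_bx_b,\qquad\hat G(z)=\big(W(H-z)W+X\big)^{-1},\qquad\ell=\ell(z,w)=\hat G(z)D\hat G(w).$$
We define $a(z)$ using this $\hat G$. The second identity in (2.2) still holds, with $t$ in place of $\eta$.

Spectral parameters satisfy $|\mathrm{Re}\,z-E|\le Ct$ and $\eta/4\le|\mathrm{Im}\,z|\le3/2$. We shrink this domain slightly when using Cauchy's formula. Put $\omega(z)=z+t\mu(z)$, so that $|\mathrm{Im}\,\omega(z)|\ge2t$.

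By (G2), $\Phi$ is the sum of an operator of norm at most $\beta$ and an operator of norm at most $C$ and rank at most $2nm^{0.01}$. We apply Bessel's inequality to the second part and obtain
$$\frac1m\sum_b\|\Phi(Bx_bB')\|_2^2\le P\beta^2\qquad\text{if }\|B\|,\|B'\|\le P.\tag{3.1}$$
The same holds for $\Phi^\circ$. It also holds on average over $B'$, provided the averages of $B'B'^*$ and $B'^*B'$ are at most $P$.

### 3.1 Operators on Gaussian polynomials

**Lemma 3.1.** *The map $g\mapsto X$ is $C\sqrt\varepsilon$-Lipschitz in operator norm. There is a convex set $\mathcal G$, with $\mathbb P(g\notin\mathcal G)\le e^{-c/\varepsilon}$, on which*
$$\|X\|\le n^2,\qquad\|\hat G(z)\|\le n^C\max(1,t/|\mathrm{Im}\,z|).$$

*Proof.* For unit vectors $u,v$ we have
$$m^{-1}\sum_b|u^*x_bv|^2=\mathrm{Tr}\,uu^*\Phi(vv^*)\le\varepsilon+1/K.$$
This gives the Lipschitz bound.

Let $Q$ be the spectral projection on $|H-E|\ge n^5t$. By (2.6), $\|Q\Phi(1)Q\|\le Cn^{-4}$. Take
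$$\mathcal G=\{\|X\|\le n^2,\ \|QXQ\|\le1/4\}.$$
Its probability is estimated by the matrix Khintchine inequality [27] and Gaussian concentration.

Let $v$ be a unit vector and $h=\|\hat G(z)^{-1}v\|$. Taking imaginary parts gives $v^*Dv\le ht/|\mathrm{Im}\,z|$, and hence $\|(1-Q)v\|^2\le Cn^5ht/|\mathrm{Im}\,z|$. The block $Q\hat G(z)^{-1}Q$ has an inverse of norm at most $4$. Therefore $\|Qv\|\le4(h+n^2\|(1-Q)v\|)$. These two bounds give the required lower bound on $h$. ∎

We now let operators act on vector valued polynomials in $g$, equipped with the Gaussian $L^2$ norm. Write $\|\cdot\|_F$ for the operator norm on polynomials of degree at most $d$, where $d=R^C$ may increase from line to line. All operators below change the Hermite degree by at most $P$, so products and adjoints can be estimated in this norm. We write $P_0$ for a bound $R^C$ that does not depend on $d$.

With $\nabla=(\partial_{g_b})_b$ we have $\|\nabla\|_F^2\le d$, $\|\nabla^*\|_F^2\le d+1$, and
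$$X=L+L^*,\qquad L=\nabla^*\mathsf C,\qquad L^*BL=\Phi(B)+\nabla^*T(B)\nabla.\tag{3.2}$$

On $\mathcal G$, the matrix $B=1+\hat G_0X$ and its inverse $1-\hat GX$ have norm at most $P_0$. The Neumann series for $(BB^*)^{-1}$ therefore gives a polynomial in $g$, of degree at most $P_0$, that approximates $\hat G=B^{-1}\hat G_0$ on $\mathcal G$ within $e^{-n^2}$. We replace $\hat G$ by this polynomial, and we truncate the geometric series below in the same way. The resulting errors are exponentially small and are omitted.

We pass between pointwise bounds and $\|\cdot\|_F$ as follows. Let $F$ be one of the matrix polynomials so obtained, of degree at most $P_0$ and dimension at most $2^{Cn}$.

- A bound for $F$ on $\mathcal G$ gives the same bound for $\|F\|_F$, up to an exponentially small error. This follows from hypercontractivity and $\mathbb P(\mathcal G^c)\le e^{-c/\varepsilon}$.
- Conversely, $\mathbb E\,\mathrm{Tr}(F^*F)^q\le2^{Cn}\|F\|_F^{2q}$ for $q=n^4$. Hence $\|F\|\le2\|F\|_F$ w.o.p.
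- Suppose $F$ is Hermitian, $\|F\|\le P_0$ on $\mathcal G$, and $F\le b$ as a quadratic form on polynomials of degree at most $d$, where $0\le b\le P_0$. The moment of order $2P_0n^4$ of $F+P_0+1$ shows that $F\le b+1$ w.o.p.

### 3.2 Factorization of the resolvent

It suffices to treat the upper half-plane.

**Lemma 3.2.** *Fix a spectral parameter $z_0$. On the disc $|z-z_0|\le t/n^2$ there is a deterministic analytic function $M=M(z)=\hat G_0(z+t\mu(z_0))+O(P\varepsilon_1)$ such that*
$$(1+L^*M)M^{-1}(1+ML)=W(H-z)W+X+\mathcal E,\qquad\mathcal E=\mathcal E_1+\nabla^*T(M)\nabla.\tag{3.3}$$
*Here $\mathcal E_1$ is a deterministic matrix, and*
$$\|\mathcal E_1\|+\|T(M)\|\le P\varepsilon_1,\qquad\|\mathcal E_1\|_2\le P/m,\qquad\|(ML)^k\|_F\le n^2\quad(k\le2n).$$
*If $\mathrm{Im}\,z\ge\eta/4$, then $\mathcal V=(1+ML)^{-1}$ and $\mathcal V'=(1+L^*M)^{-1}$ have norm at most $P_0$. The same bounds hold with $M^*$ in place of $M$.*

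*Proof.* Let $\omega=z+t\mu(z_0)$ and $\Sigma_0=\mu(z_0)D$. Define
$$M_i=(W(H-z)W-\Sigma_i)^{-1},\qquad\Sigma_{i+1}=\Phi(M_i),\qquad\Delta_i=\Sigma_{i+1}-\Sigma_i.$$
Then $M_0=\hat G_0(\omega)$ has norm at most $C$. By Lemma 2.4, $\|\Delta_0\|\le P\varepsilon_1$ and $\|\Delta_0\|_1\le P$. Since $\Delta_{i+1}=\Phi(M_{i+1}\Delta_iM_i)$, we get $\|\Delta_i\|+\|M_i-M_0\|\le P\varepsilon_1$ for $i\le40$.

On $L^2(\tau)$, the map taking $\Delta_i$ to $\Delta_{i+1}$ is within $C\varepsilon$ of the rank one map $B\mapsto\tau(DM_0BM_0)D$. The square of this map carries the factor $\tau(DM_0DM_0)=t\langle G(\omega)^2\rangle=O(P\varepsilon_1)$. Thus $\|\Delta_{i+2}\|_2\le C\varepsilon\|\Delta_i\|_2$. Take $M=M_{40}$ and $\mathcal E_1=\Delta_{40}$. Then (3.3) follows from (3.2).

Next, $M^*DM=(t/\mathrm{Im}\,\omega)\,\mathrm{Im}\,\hat G_0(\omega)+O(P\varepsilon_1)$. By (3.2) and (2.5),
$$(ML)^*D(ML)\le qD+P\varepsilon_1,\qquad q=1-\mathrm{Im}\,z/\mathrm{Im}\,\omega.$$
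By (2.3), $M^*M\le C\int_t^1\mathrm{Im}\,\hat G_0(E+iy)\,dy/y$. In the same way, then, $(ML)^*(ML)\le CnD+P\varepsilon_1$. For $\nu\ge R^{-2}$ it follows that
$$(ML)^*(D+\nu)(ML)\le\max(q+Cn\nu,\tfrac12)\,(D+\nu).$$
On the whole disc $q\le1+n^{-2}$, and the choice $\nu=n^{-3}$ bounds $(ML)^k$ for $k\le2n$. If $\mathrm{Im}\,z\ge\eta/4$, then $q\le1-c/R$, and the choice $\nu=R^{-2}$ gives $\|(ML)^k\|_F\le CRe^{-ck/R}$. ∎

For $\mathrm{Im}\,z\ge\eta/4$ we conclude that
$$\hat G=\mathcal A+\mathcal A\mathcal E\mathcal A+O(P\varepsilon_1^2),\qquad\mathcal A=\mathcal VM\mathcal V',\qquad\|\mathcal E\|_F\le P\varepsilon_1.\tag{3.4}$$

### 3.3 Escape from small subspaces

Let $Z$ be a deterministic operator defined on $\mathbb C^{\mathcal N}\otimes\mathcal K$, where $\mathcal K$ is any auxiliary space. Its *size* is
$$s(Z)=\|\tau_1(Z^*Z)\|^{1/2},$$
where $\tau_1$ is $K^{-1}$ times the partial trace over $\mathbb C^{\mathcal N}$. The operators $M$, $L$ and $\Phi$ act trivially on $\mathcal K$.

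**Lemma 3.3.** *For $n\le k\le2n$,*
$$\|Z(ML)^k\|_F^2\le P\,s(Z^*Z)\le P\,\|Z\|\,s(Z).$$

*Proof.* The following facts are used:
$$s(\Phi^\circ(B))\le\varepsilon\,s(B),\qquad s(|B|)=s(B),\qquad\|\tau_1(DB)\|\le C\,s(B),\qquad\|B\|\le\mathcal N\,s(B).$$
The first is (G2), applied to each $\mathcal N\times\mathcal N$ component of $B(1\otimes\xi)$, $\xi\in\mathcal K$. The third is the Cauchy–Schwarz inequality. The last follows from $B^*B\le\mathcal N\,(1\otimes\mathrm{Tr}_1B^*B)$.

Put $A_0=Z^*Z$ and $A_{i+1}=(d+1)\,|\Phi^\circ(M^*A_iM)|$. Then $s(A_i)\le(Cd\varepsilon)^is(A_0)\le2^{-i}s(A_0)$. Deterministic matrices commute with $\nabla^*$, so
$$(ML)^*A_i(ML)\le(d+1)\,\Phi(M^*A_iM)\le Cd\,s(A_i)+A_{i+1}.$$
We iterate this inequality. On each scalar term we use $\|(ML)^j\|_F\le n^2$, so the factors $d+1$ do not accumulate there. This gives
$$\|Z(ML)^k\|_F^2\le Cdn^4\sum_{i<k}s(A_i)+\mathcal N\,s(A_k).$$
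Since $\mathcal N\le2^n$, the lemma follows. ∎

The error in the factorization behaves like an operator of small size. This improvement on $\varepsilon_1$ is what prevents errors from growing with the scale.

**Lemma 3.4.** *$\|\mathcal E(ML)^{2n}\|_F+\|(L^*M)^{2n}\mathcal E\|_F\le Pm^{-1/8}$.*

*Proof.* By taking adjoints, it suffices to treat the first term. Lemma 3.3 handles $\mathcal E_1$. Write $T=T(M)$. From $\nabla ML=ML\nabla+M\mathsf C$ we get
$$T\nabla(ML)^{2n}=\sum_{i<60}T(ML)^iM\mathsf C\,(ML)^{2n-1-i}+T(ML)^{60}\nabla(ML)^{2n-60}.$$

In the $i$-th summand, move the $i$ creation operators in $(ML)^i$ to the left, at the cost of a factor $P$. What remains of $T(ML)^iM\mathsf C$ is the deterministic column
$$Z_i=m^{-(i+1)/2}\big(\Phi(Mx_bMx_{c_1}\cdots Mx_{c_i}M)\big)_{b,c_1,\dots,c_i}.$$
It is a product of $T$ and factors $M\mathsf C$, so $\|Z_i\|\le P\varepsilon_1$. By (3.1), $s(Z_i)\le P\beta$. Lemma 3.3 bounds the summand by $P(\varepsilon_1\beta)^{1/2}=Pm^{-0.16}$.

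For the last term, let $A_0=T^*T$ and $A_{i+1}=\Phi(M^*A_iM)$. Then $\|T(ML)^{60}v\|^2\le P\,(v,A_{60}v)$. We have $\|\tau_1A_0\|\le P\|\Gamma\|/m\le Pm^{-1/2}$, and the same bound holds for $\tau_1A_i$, $i\le60$. Separating the rank one part of $\Phi$ at each step gives
$$A_{60}=A'+A'',\qquad\|A'\|\le Pm^{-1/2},\qquad s(A'')\le P\varepsilon^{60}=Pm^{-3}.$$
Moreover $A''\le B\otimes1$, where $B=m\,\mathrm{Tr}_{\mathbb C^m}|A''|$ has size at most $P/m$. The matrix $B$ commutes with $\nabla$, so Lemma 3.3 applies with $Z=B^{1/2}$. The last term is therefore at most $Pm^{-1/4}$. ∎

**Proposition 3.5.** *If $\mathrm{Im}\,z_0=\eta$, then w.o.p. $B=\eta^r\hat G^{(r)}(z_0)$ satisfies*
$$\|\Phi(B)\|,\ \|T(B)\|,\ |\tau(DB)|\le Pm^{-1/8}.$$

*Proof.* Each of $\Phi(\hat G)$, $T(\hat G)$ and $\tau(D\hat G)$ has the form $Z(\hat G\otimes1)Z'^*$, where $Z$ and $Z'$ have norm at most $P$ and size at most $Pm^{-1/4}$. For $\Phi$ take $Z=Z'=\mathsf C^*$, which has $s(\mathsf C^*)^2=\|\Gamma\|/m$. For $T$ take $\mathsf C^*\otimes1$, composed on one side with the swap of the two copies of $\mathbb C^m$. For the trace take the functional $\tau(D^{1/2}\,\cdot)$ on $L^2(\tau)$, whose size is at most $1/K$.

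Insert (3.4) for $|z-z_0|\le\eta/2$. Every $\mathcal V$ has $Z$ or $\mathcal E$ on its left, and every $\mathcal V'$ has $\mathcal E$ or $Z'^*$ on its right. By Lemmas 3.3 and 3.4, we may cut all these series after $2n$ terms, with error $Pm^{-1/8}$.

The resulting expression is analytic, with $\|\cdot\|_F\le P$, on the much larger disc of radius $t/n^2$. Cauchy's formula bounds the $r$-th derivative, multiplied by $\eta^r$, by $P(n^2/R)^r+Pm^{-1/8}$. Finally $(n^2/R)^r\le1/m$. ∎

### 3.4 Products of resolvents

Consider a product of at most four tensor factors $\mathbb C^{\mathcal N}$. Each factor carries a spectral parameter $z_i$ and either the matrices $(H,x_b)$ or their complex conjugates. Two factors of opposite type are identified with $L^2(\tau)$, on which they act by left and right multiplication.

Let $\Phi_{ij}=m^{-1}\sum_bx_b^{(i)}x_b^{(j)}$. By (G2), it equals $|D\rangle\langle D|+O(\varepsilon)$ for opposite types and $O(\varepsilon)$ for equal types.

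For $F=\prod_{j\ge2}\hat G_j$ we have $[L_1^*,F]=-\sum_jF\Phi_{1j}\hat G_j$. We commute $\mathcal V_1'$ through $F$ and use (3.4). This gives
$$\hat G_1F=\mathcal V_1M_1F\mathcal V_1'+\sum_j\hat G_1F\,|D\rangle\langle D|_{1j}\,\hat G_jM_1\mathcal V_1'+O(P\varepsilon),\tag{3.5}$$
where $j$ runs over the factors of type opposite to the first. Note that $\hat G_1\hat G_j|D\rangle$ is a vector $\ell$.

For a deterministic tensor $v$, let $\ell^*v$ be its contraction with $\ell$ on a pair of opposite factors. Here $\ell$ is regarded as a vector of length $\|\ell\|_2\le P$. Let $\Lambda(v)$ be the largest value of $(\mathbb E\|\ell^*v\|^2)^{1/2}$ over these pairs.

**Proposition 3.6.** *We have $\|\mathbb E\hat G(z)-\hat G_0(\omega(z))\|\le P\varepsilon_1$, and*
$$\Big|\Big(v,\Big[\mathbb E\bigotimes_i\hat G(z_i)-\bigotimes_i\hat G_0(\omega(z_i))\Big]v\Big)\Big|\le P\big(\varepsilon\|v\|+\Lambda(v)\big)\|v\|.$$

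*Proof.* The operators $\mathcal V'$ and $\mathcal V^*$ fix constant polynomials. So (3.4) gives the first claim, and the first term of (3.5) has expectation $M_1\mathbb EF$. Repeat this with the remaining factors. The matrices $M_i$ already extracted act outside the pairs that are contracted later. ∎

Fix an admissible real part $E'$ and put $\mathcal W=\int_\eta^1\mathrm{Im}\,\hat G(E'+iy)\,dy/y$. Its norm can be of order $R$. On small subspaces it is bounded independently of $R$.

**Proposition 3.7.** *Let $\Pi$ be a deterministic projection on one or two factors, of size at most $m^{-0.01}$ with respect to each factor. W.o.p. we have $\|\Pi\mathcal W\Pi\|\le n^C$ for one factor, and $\|\Pi(\mathcal W\otimes\mathcal W)\Pi\|\le n^C$ for two factors of equal type. For two factors of opposite type, w.o.p.*
$$\Pi(\mathcal W\otimes\overline{\mathcal W})\Pi\le n^C+P\int\Pi|\ell\rangle\langle\ell|\Pi\,d\nu(z,w),\tag{3.6}$$
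*where $\nu$ is a probability measure on pairs with real part $E'$ and $\eta\le|\mathrm{Im}\,z|,|\mathrm{Im}\,w|\le1$.*

*Proof.* It is enough to estimate $\Pi\hat G_1\hat G_2\Pi$, because $\int_\eta^1dy/y\le n$. By (3.4), the first term of (3.5) contributes
$$\Pi\,\mathcal V_1\mathcal V_2M_1M_2\mathcal V_2'\mathcal V_1'\,\Pi+O(P\varepsilon_1).$$
The operators $\mathcal V_1$ and $\mathcal V_2$ commute, and so do $\mathcal V_1'$ and $\mathcal V_2'$. Lemma 3.3 therefore lets us cut all four series after $2n$ terms, with error at most $1$. By Lemma 3.2, the result has norm at most $n^C$. The case of one factor is the same.

The sum in (3.5) contributes $\Pi|\ell\rangle B$ with $\|B\|_F\le P_0$. The quadratic form of this operator is bounded in modulus by that of $1+P_0^2\,\Pi|\ell\rangle\langle\ell|\Pi$. Section 3.1 turns the resulting form inequality into (3.6). ∎

It remains to control the vectors $\ell$.

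**Lemma 3.8.** *W.o.p., for all $z,w$ with the same real part, and for every family,*
$$|\tau(D\hat G(z))-\mu(z)|\le P\varepsilon_1,\qquad|t\,a'(z)|\le n^Cm^{0.2},$$
$$|(\tau(\ell\hat A_i))_i|\le Pm^{0.2},\qquad\|\Phi^\circ(\ell)\|_2\le Pm^{-0.06}.$$

*Proof.* Gaussian integration by parts gives
$$\mathbb E\hat G-\hat G_0(\omega)=\hat G_0(\omega)\,\mathbb E\big[(\Phi(\hat G)-\mu(z)D)\hat G\big].$$
This matrix has $\|\cdot\|_1\le P$ and operator norm at most $P\varepsilon_1$. So its $L^2$ norm is at most $P\sqrt{\varepsilon_1}=Pm^{-0.06}$. The same interpolation and (2.5) give $\|\Phi^\circ(\mathbb E\hat G)\|_2\le Pm^{-0.06}$.

We have $\partial_{g_b}\hat G=-m^{-1/2}\hat Gx_b\hat G$. On $\mathcal G$, the differentials of $\tau(D\hat G)$, of $a(z)$ and of $\Phi^\circ(\hat G)\in L^2(\tau)$ therefore have Hilbert–Schmidt norms at most $Pm^{-1/4}$, $P$ and $P\beta$. These bounds follow respectively from Bessel's inequality, from Hölder's inequality with $\|\Gamma\|_{HS}\le P\sqrt m$, and from (3.1). The Poincaré inequality and Gaussian concentration give the first claim, together with
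$$a(z)=a_0(\omega(z))+O(Pm^{0.19}),\qquad\|\Phi^\circ(\hat G(z))\|_2\le Pm^{-0.06}.$$
Cauchy's formula and Lemma 2.4 now bound $t\,a'(z)$. Since $\mathrm{Im}\,a_0(E+it)=0$, we also get $|\mathrm{Im}\,a(z)|\le Pm^{0.2}$ for $|\mathrm{Im}\,z|\le t$.

The bounds on $\ell$ follow from (2.2) by integrating derivatives along the vertical line. When $z$ and $w$ lie in opposite half-planes, we use the bound on $\mathrm{Im}\,a$ to cross the real axis. ∎

## 4 Proof of Proposition 2.3

Let $(E,t)$ be regular and $\eta=t/R$. Put $\theta=\sqrt{t/m}\,g$, supported on the pool, and
$$\sigma=\sum_b\theta_b\,c(H_b)+\frac12\sum_{a,b}\theta_a\theta_b\,c(H_{ab}).$$
W.o.p. $|\theta|_1\le2\sqrt{tm}$. We expand $H(\theta)$ by Taylor's formula, using (G3) for the second order terms and Proposition 2.2(a) for the remainder. This gives
$$W\big(H(\theta)-\sigma-H\big)W=X+O(\sqrt t\,m^3)=X+O(m^{-2}).\tag{4.1}$$
Similarly, for a member $A$ of a family, $\sqrt t\,W(A(\theta)-A)W$ is a multiple of $D$ plus an error. In both $\|\cdot\|$ and $\|\cdot\|_2$, this error is $O(\sqrt t\,m^3)$ for $A=H_b$ and $O(Pm^{-1/2})$ for $A=H_{ab}/m$. By Lemma 3.1, the weighted resolvent of $H(\theta)-\sigma$ is $\hat G+O(Pm^{-2})$. These errors are smaller than all those below, and we omit them.

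Let $E'=E-t\,\mathrm{Re}\,\mu(E+i0)$. We show that, if $\mathcal N\eta\ge R^{C_1}\sqrt m$, then w.o.p. the frame $(E'+\sigma,\eta)$ is good for $H(\theta+\cdot)$, with room to spare in each inequality.

Mark the quantities of the new frame by a tilde, and put $J=\tilde WW^{-1}$. Then
$$J^*J\le C\mathcal W\le P,\qquad\tilde A_i=R^{-1/2}J(\hat A_i+\delta_iD)J^*.\tag{4.2}$$
The vector $\delta$ is determined by $\tau\big((\hat A_i+\delta_iD)\,\mathrm{Im}\,\hat G(E'+i\eta)\big)=0$. Lemma 3.8 gives $|\delta|\le Pm^{0.2}$.

**Condition (G1).** By (4.2), (2.4) and Proposition 3.5, the three quantities are at most $Pm^{-1/8}\le\varepsilon_1/2$.

**Condition (G2).** Let $\Theta$ be $\Phi^+$ or $\Phi^\circ$, and accordingly let $\mathbf J$ be $J\otimes J$ or $J\otimes\bar J$. The rank one part of $\Phi$ transforms exactly under the change of frame, so
$$\tilde\Theta=R^{-1}\mathbf J\big(\Theta+O(Pm^{-1/4})\big)\mathbf J^*.$$
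With respect to either factor,
$$s(\Theta)^2\le C\|\Gamma\|\,\|\Phi(1)\|/m+CK^{-2}\le Pm^{-1/2}.$$

Let $\Pi$ be the spectral projection on $|\Theta|>\varepsilon m^{-0.005}$. Its size is at most $m^{-0.01}$. If $\Theta=\Phi^\circ$, Lemma 3.8 gives $\|\Pi\ell\|_2\le Pm^{-0.005}$. In both cases Proposition 3.7 yields $\|\mathbf J\Pi\|^2\le n^C$. Hence
$$\|\tilde\Theta\|\le R^{-1}\big(n^C\varepsilon+P\varepsilon m^{-0.005}\big)\le\varepsilon/2.$$

Next let $\Pi$ be the spectral projection on $\beta m^{-0.005}<|\Phi^\circ|\le\beta$. Its size is at most $Pm^{-0.045}$. The integral term in (3.6) has trace at most $P$, so $\mathbf J\Pi$ has at most $P$ singular values above $n^C$. Thus the number of singular values of $\tilde\Phi^\circ$ above $\beta/2$ exceeds the number of singular values of $\Phi^\circ$ above $\beta$ by at most $P\le m^{0.01}$.

**The first bound in (G3).** Let $\Pi$ be the spectral projection on $|\hat A_i|>m^{0.3}$. Then $s(\Pi)^2=\tau(\Pi)\le Pm^{-0.1}$. By Proposition 3.7,
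$$\|\tilde A_i\|\le R^{-1/2}\big(n^Cm^{1/3}+Pm^{0.3}\big)\le m^{1/3}/2.$$

**The second bound in (G3).** The vector to be estimated is
$$R^{-1/2}\big(t\,a'(z)+t\,\partial_z\tau(D\hat G(z))\,\delta\big)\qquad\text{at }z=E'+i\eta.$$
By Lemma 3.8 and Cauchy's formula, its length is at most $R^{-1/2}(n^C+P\varepsilon_1)m^{0.2}\le m^{0.2}/2$.

**The third bound in (G3).** This quantity does not contract, so we must not lose even a constant factor. Let $\Gamma_g$ be the matrix with entries $\tau(\hat A_i\,\mathrm{Im}\,\hat G(z)\,\hat A_k\,\mathrm{Im}\,\hat G(z'))$, where $z=E'+iy$ and $z'=E'+iy'$. Then
$$\|\tilde\Gamma(y,y')-\Gamma_g\|_{HS}\le P|\delta|\big(\|\Gamma\|^{1/2}+|\delta|\big)\le Pm^{0.45}.$$

The number $\|\Gamma_g\|_{HS}^2$ is the quadratic form of a product of four factors $\mathrm{Im}\,\hat G$ at the vector
$$v=\sum_i\hat A_i\otimes\hat A_i\in L^2(\tau)^{\otimes2},\qquad\|v\|=\|\Gamma\|_{HS}\le P\sqrt m.$$
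Contracting $v$ with $\ell$ inside one copy of $L^2(\tau)$ gives a vector of length at most $\|\Gamma\|^{1/2}Pm^{0.2}\le Pm^{0.45}$. Contracting across the two copies gives the length $K^{-1}\|\sum_i\hat A_i\ell^*\hat A_i\|_2\le Pm/K$. If $C_1$ is large, the error in Proposition 3.6 is therefore $o(m)$.

The choice of $E'$ gives $|\mathrm{Re}\,\omega(z)-E|\le Cty$. Hence $\hat G_0(\omega(z))=\hat G_0(E+iy_*)+O(t)$ for some $y_*\in[t,1]$. So the main term is controlled by (G3) in the frame $(E,t)$, and
$$\mathbb E\|\Gamma_g\|_{HS}\le\big(\log_2(1/t)+o(1)\big)\sqrt m.$$
On $\mathcal G$, the function $\|\Gamma_g\|_{HS}$ is $P\sqrt{\varepsilon m}$-Lipschitz. By concentration, w.o.p. $\|\tilde\Gamma(y,y')\|_{HS}\le(\log_2(1/t)+1)\sqrt m$. This completes the step.

**The induction.** Start from Proposition 2.2(b), and halve the smallest height at each stage. The map $E\mapsto E'+\sigma$ is continuous and moves points by at most $C\sqrt{tm}$. Its image therefore covers a slightly smaller interval, and the total loss over all stages is $o(1)$.

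Since $g$ is independent of the circuit, $H(\theta+\cdot)$ has the law of $H(\cdot)$. A union bound over a net of heights shows that the failure probabilities satisfy $p_{k+1}\le2^{Cn}(p_k+e^{-n^3})$. There are at most $n$ stages, which proves Proposition 2.3. ∎

## 5 Proof of Theorems 1.1, 1.2 and 1.3

We apply Proposition 2.3 with $R=R_0=n^B$ to all pools of size at least $R_0^{A_0}$. The absolute constants $B\ge B_0$, $A_1\ge A_0$ and $A_*$ are taken large, in this order.

### 5.1 Proof of Theorem 1.3

Take a pool of size $R_0^{A_0}$. By Proposition 2.3 and (2.5), $\langle G(E+i\eta)\rangle-\mu(E+i\eta)\to0$ at a height $\eta=n^C/\mathcal N$, uniformly for $E$ near the image of $I_0$. Integrating the imaginary part in $E$ gives the eigenvalue count on every interval of length at least $n\eta$. ∎

### 5.2 The covariance at the last scales

The induction for the full pool stops when the window contains $K_0=R_0^{C_1}\sqrt{m_*}$ eigenvalues. We use smaller pools to follow its covariance further.

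Let $R_1=m_*^{1/A_0}$ and $K_1=K_0/R_1$. Then put $K_{j+1}=K_j/R_0$ until we reach $K_f\in[R_0^{A_1},R_0^{A_1+1})$. Let $t_j=K_j/\mathcal N$. Step $0$ uses the full pool and the ratio $R_1$. Step $j\ge1$ uses a pool of size $\lfloor K_j\rfloor$ and the ratio $R_0$.

Start from $\theta_0=0$ and an energy $E_0$ that is uniform on a compact interval in the interior of $I$. At step $j$, perturb $H(\theta_j+\cdot)$ in the frame $(E_j,t_j)$ as in (4.1). This produces $\theta_{j+1}$ and a shift $\sigma_j$. Put
$$E_{j+1}=E_j+\sigma_j+t_j\xi_j,$$
where the $\xi_j$ are independent and uniform on $[-1,1]$. By stationarity, all these frames are regular with probability $1-o(1)$. Expectations below are restricted to this event and to the events on which (4.1) and Lemma 3.1 hold.

Let $W_j$ be the weight of the $j$-th frame, and let $c_b=c(H_b)$ in the initial frame. Let $\mathsf G$ be a GUE matrix with entries of variance $1/\mathcal N$. Define
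$$V=\frac1{m_*}\sum_b(H_b-c_b)\otimes(H_b-c_b)-\mathbb E\,\mathsf G\otimes\mathsf G,\qquad V_j=t_j(W_j\otimes W_j)V(W_j\otimes W_j).$$

**Lemma 5.1.** *Given any absolute exponent $C'$, if $A_*$ is large enough then $\|V_f\|_{HS}\le K_f^{-C'}$ with probability $1-o(1)$.*

*Proof.* View $V_j$ as a tensor with four indices. One step maps such a tensor $v$ to $\tilde v=R^{-1}(J\otimes\bar J\otimes J\otimes\bar J)v$. By (4.2) and Proposition 3.6,
$$\mathbb E\|\tilde v\|_{HS}^2\le R^{-2}\big(n^C\|v\|_{HS}^2+P\Lambda(v)\|v\|_{HS}\big).\tag{5.1}$$

At step $0$ we have $\|V_0\|_{HS}\le K_0\|\Gamma\|_{HS}/m_*+C\le R_0^C$. One contraction of $V_0$ with $\ell$ is governed by $\Phi^\circ$ and has length at most $P\varepsilon$. By Lemma 3.8, the other has length at most $P(K_0m_*^{-0.55}+K_0^{-1})$. Hence $\mathbb E\|V_1\|_{HS}\le R_0^C/R_1$.

There are two ways to group the four indices into two pairs of opposite type. Each turns $v$ into a matrix. Let $\|v\|_{(1)}$ and $\|v\|_{(2)}$ be the trace norms of these matrices. With $Q=R_0^C$ sufficiently large, put
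$$|||v|||=\inf\big\{Q\|v_0\|_{HS}+\|v_1\|_{(1)}+\|v_2\|_{(2)}:\ v=v_0+v_1+v_2\big\}\ \ge\ \|v\|_{HS}.$$
We claim that $\mathbb E|||\tilde v|||\le n^C|||v|||$ at every step $j\ge1$.

For the trace norms we average over $\xi_j$. We have
$$\int_{-1}^1|x-t\xi-i\eta|^{-2}\,d\xi\le CR\,|x-it|^{-2}.$$
Apply this and the Cauchy–Schwarz inequality in the eigenbasis of $H(\theta_{j+1})$. For every matrix $B$ we obtain
$$\mathbb E_\xi\|JBJ^*\|_{HS}^2\le CR\,\|J_*BJ_*^*\|_{HS}^2\le n^CR\,\|B\|_{HS}^2.$$
Here $J_*$ is defined like $J$ but at height $t_j$, so that $\|J_*\|\le n^C$ by Lemma 3.1. Decomposing into rank one terms gives $\mathbb E\|\tilde v_i\|_{(i)}\le n^C\|v_i\|_{(i)}$.

For $v_0$, put $h=\|v_0\|_{HS}/Q$. Choose the decomposition $v_0=w_0+w_1+w_2$ that minimizes
$$\tfrac12\|w_0\|_{HS}^2+h\big(\|w_1\|_{(1)}+\|w_2\|_{(2)}\big).$$
Comparison with $w_0=v_0$ gives $\|w_0\|_{HS}\le\|v_0\|_{HS}$ and $\|w_1\|_{(1)}+\|w_2\|_{(2)}\le Q\|v_0\|_{HS}$. By optimality, both matrices associated with $w_0$ have operator norm at most $h$. So $\Lambda(w_0)\le Ph$, and (5.1) gives $\mathbb E\|\tilde w_0\|_{HS}\le\|v_0\|_{HS}$. This proves the claim.

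There are at most $A_*/B$ steps, so the total loss is $m_*^{C/B}$. This is at most $R_1^{1/2}$ when $B$ is large. Thus $\mathbb E\|V_f\|_{HS}\le R_0^Cm_*^{-1/(2A_0)}$, and Markov's inequality finishes the proof. ∎

### 5.3 Proof of Theorem 1.1

Write $K=K_f$, $H_f=H(\theta_f)$ and $z_f=E_f+it_f$, and work in the frame $(E_f,t_f)$. Make a last perturbation $\theta'=\sqrt{t/m_*}\,g$ with the full pool, where $t=K^{-0.05}t_f$. We expand around $\theta=0$ as in (4.1). Since $\|W_fW_0^{-1}\|$ is polynomial in $n$,
$$H(\theta_f+\theta')-\sigma_f=H_f+\sqrt t\,X_*+W_f^{-1}O(2^{-cn})W_f^{-1},$$
where $X_*=m_*^{-1/2}\sum_bg_b(H_b-c_b)$ and $\sigma_f$ is a scalar. The remainder is negligible in all the estimates below.

**The self-energy.** Put $V[B]=\mathbb E\,X_*BX_*-\langle B\rangle$. The matrices $\sqrt{t_f}\,W_f(H_b-c_b)W_f$ differ from the centered directions of the final frame by $\delta_bD$, up to exponentially small errors. Testing $V_f$ against $D\otimes D$ gives $m_*^{-1}\sum_b\delta_b^2\le CK^{-2}$.

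The average over the full pool is the average over all pools of size $\lfloor K\rfloor$, and the final frame is regular for each of these. By (2.4) and (2.5), the Hermitian matrix
$$Z=-t\,V\big[\mathrm{Re}\,(H_f-z_f)^{-1}\big]$$
satisfies $\|W_fZW_f\|\le n^CK^{-0.17}$.

**Comparison with the GUE.** Interpolate by
$$H^s=H_f+(1-s)Z+\sqrt t\,\big(\sqrt s\,X_*+\sqrt{1-s}\,\mathsf G\big),\qquad0\le s\le1.$$
By (2.6) and the matrix Khintchine inequality, w.o.p. $W_f(H^s-H_f)W_f$ has operator norm $o(1)$ and Hilbert–Schmidt norm at most $K^C$. So the weighted resolvent $\hat G^s$ of $H^s$ is bounded at $z_f$. The resolvent identity then gives $\|\hat G^s(z)\|\le Ct_f/|\mathrm{Im}\,z|$ for $|z-E_f|\le t_f$. It also shows that
$$\hat G^s(z)D\hat G^s(z)\qquad\text{and}\qquad\hat G^s(z)-W_f^{-1}\mathrm{Re}(H_f-z_f)^{-1}W_f^{-1}\tag{5.2}$$
have Hilbert–Schmidt norms at most $K^C(t_f/|\mathrm{Im}\,z|)^2$.

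Let $F(H)=\exp\big(i\,\mathrm{Tr}\,\varphi(\mathcal N(H-E_f))\big)$ with $\varphi\in C_c^\infty(\mathbb R)$. Represent $\varphi$ by the Helffer–Sjöstrand formula, with an almost analytic extension of order four. Gaussian integration by parts expresses $\frac d{ds}\mathbb EF(H^s)$ through two kinds of terms:
$$t\,\mathrm{Tr}\big(V\,G^s(z)^2\otimes G^s(w)^2\big)\qquad\text{and}\qquad t\,\mathrm{Tr}\Big(G^s(z)^2\,V\big[G^s(z)-\mathrm{Re}(H_f-z_f)^{-1}\big]\Big).$$
The subtraction in the second term comes from $Z$. Both terms pair $V_f$ with two matrices from (5.2). Therefore
$$|\mathbb EF(H^1)-\mathbb EF(H^0)|\le K^C\|V_f\|_{HS}+o(1)=o(1).$$

For a pool of size $\lfloor K\rfloor$, the local law (2.5) for $H_f$ holds down to height $t/n$. Adding $Z$ changes the Stieltjes transform at heights comparable to $t$ by at most $n^CK^{0.1-0.17}=o(1)$. So Lemma B.1 applies to $H^0=H_f+Z+\sqrt t\,\mathsf G$, along subsequences on which $E_f$ converges. We conclude that the unfolded eigenvalues of $H(\theta_f+\theta')$ near $E_f+\sigma_f$ converge to the sine process.

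**The law of the final energy.** In a regular frame of height $t_j$,
$$\partial_E\,c(A)=\mathrm{Im}\langle G^2(A-c(A))\rangle/\mathrm{Im}\langle G\rangle.$$
By (G3), this has length $O(m^{0.2}t_j^{-1/2})$ for every family. Hence w.o.p. $|\partial_E\sigma_j|\le n^Cm^{-0.3}$, uniformly in $E$. Likewise $\partial_{E_0}\sigma_f=o(1)$.

Condition on everything except $E_0$. The map $E_0\mapsto E_f+\sigma_f$ then has derivative $1+o(1)$ and moves points by $o(1)$. By stationarity, the pair $(H(\theta_f+\theta'),E_f+\sigma_f)$ is within $o(1)$ of $(H,E_0)$ in total variation.

This proves convergence to the sine process for $H$ at a uniform energy in any subinterval, and hence at an energy with any continuous density. The change of variables from $E$ to $u$ gives Theorem 1.1. ∎

### 5.4 Proof of Theorem 1.2

Fix $l>0$. Let $n_l(u)$ be $1/l$ times the number of indices $i$ with $0\le N\rho(u)(\lambda_i-u)\le l$. Let $f_l(u)$ be the same count restricted to the indices with $N\rho(\lambda_i)(\lambda_{i+1}-\lambda_i)\le s$.

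Both converge in law by Theorem 1.1. By Theorem 1.3, $\mathbb En_l\to1$, which is the mean of the limit. So $n_l$ is uniformly integrable, and hence so is $f_l$. The sine process is ergodic and has spacing density $p_2$. Therefore
$$\lim_{l\to\infty}\limsup_{n\to\infty}\ \mathbb E\Big|f_l(u)-\int_0^sp_2\Big|=0.$$
Up to $o(1)$, the integral $\int_{I_0}f_l(u)\rho(u)\,du$ is $1/N$ times the numerator in Theorem 1.2. Theorem 1.3 gives the denominator. ∎

## Appendix A: Proof of Proposition 2.2

We use the following theorem of Baer and Haah [1]. If $U$ is a brickwork circuit with $l$ periods, then for every $k$ the operator $\mathbb E\,U^{\otimes k}\otimes\bar U^{\otimes k}$ is within $(1-2^{-53})^l$ of its Haar value in norm. An inverse polynomial gap, as in [7, 11], would also suffice. Unbalanced moments vanish for both laws.

In this appendix, $\mathrm{poly}$ denotes a power of $n$ whose exponent may depend on $A_*$.

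**Transfer from the Haar measure.** Let $F$ be a matrix of dimension at most $2^{Cn}$. Suppose its entries are polynomials in the entries of one block $U_b$ and their conjugates, of degree at most $\mathrm{poly}$ and with coefficients at most $e^{\mathrm{poly}}$. Let $h\ge2^{-n}$. Assume that under the Haar measure
$$\mathbb P(\|F\|>h)\le e^{-n^5},\qquad\mathbb P(\|F\|>\mathrm{poly}\cdot h)\le\exp(-2^{cn}).$$
Comparing $\mathbb E\,\mathrm{Tr}(F^*F)^{n^4}$ for the two laws shows that $\|F\|\le2h$ w.o.p. for the circuit, provided $C_*$ is large enough.

**Part (a).** For a set $S$ of indices, let $\psi_S$ be the output with $\mathsf Z$ inserted at the positions in $S$. Let $H_S$ be the corresponding matrix (2.1). Each $\psi_S$ has the law of $\psi$. By the transfer and a union bound, w.o.p. $\|H_S\|\le C$ for all $|S|\le n+3$.

We have
$$\psi(\theta)=\sum_S\ \prod_{b\in S}(i\sin\kappa\theta_b)\prod_{b\notin S}\cos\kappa\theta_b\ \psi_S.$$
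The derivative $\partial_b$ replaces $\psi_S$ by $i\kappa\psi_{S\triangle\{b\}}$. The coefficients have total modulus at most $e^\kappa$. Those with $|S|>n$ have total modulus at most $\sum_{k>n}\kappa^k/k!\le2^{-n}$, and $\|H_S\|\le2^n$ always. This proves (a).

**Reduction to Gaussian matrices.** Let $S\ne S'$ and $a=\max(S\triangle S')$. Then $(\psi_S,\psi_{S'})=(\chi,U_a^*\mathsf ZU_a\chi')$, with unit vectors $\chi,\chi'$ independent of $U_a$. By the transfer, w.o.p. this is at most $2^{-n/3}$ for all distinct $S,S'$ of cardinality at most two.

Condition on all blocks but the last, and suppose that the last block is Haar distributed. Except with probability $\exp(-2^{cn})$, the vectors $\psi_S$, $|S|\le2$, are then obtained from independent Gaussian vectors by a coefficient matrix within $2^{-cn}$ of the identity.

At heights at least $\eta_0^2/2$, the weights and resolvents are approximated within $2^{-n}$ by polynomials in $H$ of degree at most $\mathrm{poly}$. So the transfer applies to every quantity in (b) and (c). It remains to estimate these quantities when $H$, the $H_b$ and the $H_{ab}$, $a<b$, are independent Gaussian matrices of the block form (2.1).

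In that model $\langle G\rangle-\mu$ is exponentially small [2, 18]. So are the numerators $\langle A\,\mathrm{Im}\,G\rangle$ of the constants $c(A)$, for $A=H_b$ and $A=H_{ab}$. These bounds transfer as well, and we may omit the centering.

**The Gaussian estimates.** Condition on $H$. Let $\mathsf S=\mathrm{diag}(1_N,-1_p)$. Then
$$\mathbb E\,H_bBH_b=\langle B\rangle-\langle\mathsf SB\rangle\mathsf S.$$
Since $\mathsf SH\mathsf S=-H$, we have $\|W\mathsf SW\|\le C\eta^{-1/2}$ and $\|W\mathsf SW\|_{HS}^2\le Cn\mathcal N$. Therefore $\mathbb E\,\Phi^\circ(\hat G(z))$ and $\mathbb E\,\Phi^\circ$ have norms at most $n^C\sqrt\eta$. Also $\|\mathbb E\,\Phi^+\|\le2/K$.

Now $K$ is exponentially large. Outside probability $\exp(-2^{cn})$, we have $\|\hat A_i\|\le n^2$, and the matrices $\Gamma$ and $\Gamma(y,y')$ are exponentially close to their means. These means are diagonal, with entries at most $Cn^2$ and $C$ respectively. Together with Bessel's inequality, this gives (G3).

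The matrices $H_{aa}=-\kappa^2H$ are treated directly. Here $|c(H)-E|\le C\eta$, so $\|\hat H\|$ and $\|\hat H\|_2$ are bounded, and (G3) holds.

By the matrix Hoeffding inequality [27], $\Phi(\hat G(z))$, $\Phi$ and $\Phi^+$ are within $n^Cm^{-1/2}$ of their means, outside probability $e^{-n^6}$.

Finally, consider $T(B)$ with $B=\hat G(z)$. Its diagonal blocks have norm at most $n^C/m$. In the other blocks, decoupling [13] lets us replace the left factors $x_c$ by independent copies. Conditionally on the right factors, we obtain a Gaussian series whose two matrix variances are at most $C\|\Gamma\|/m$ and $n^C/m$. Hence $\|T(B)\|\le n^Cm^{-1/2}$, outside probability $Ce^{-n^6}$.

These bounds hold for $|\mathrm{Re}\,z-E|\le\eta$ and $\eta/2\le\mathrm{Im}\,z\le3$. They give (c) and (G2), and they give (G1) by Cauchy's formula. ∎

## Appendix B: The deformed GUE at short times

The following is a local version of [12, Theorem 1.2]. We use the kernel formula of [20, 12] and Biane's curve [5], as in [12].

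**Lemma B.1.** *Let $H$ be deterministic with bounded norm, and let $t\to0$ with $\mathcal Nt\ge n^2$. Suppose that $\langle G(E+t\zeta)\rangle\to\mu_0$ locally uniformly in $\mathrm{Im}\,\zeta>0$, where $\mathrm{Im}\,\mu_0>0$. Then the eigenvalues of $\mathcal N(H+\sqrt t\,\mathsf G-E)$ converge to the sine process of density $\mathrm{Im}\,\mu_0/\pi$.*

*Proof.* Let $\phi(z)=(z-E)^2/2t+\langle\log(z-H)\rangle$. By Hurwitz's theorem, $\phi$ has a critical point $\omega=E+t(\mu_0+o(1))$.

Let $\mathcal C$ be the curve $t\langle|H-z|^{-2}\rangle=1$, completed by real segments. It encloses the spectrum, and its upper half is a graph passing through $\omega$. Along this graph, $z-t\langle G(z)\rangle$ is real and increasing [5].

The eigenvalues form a determinantal process. For $x,y=E+O(1/\mathcal N)$, the formula in [12, Section 1] expresses the kernel as
$$\frac{\sin\big(\mathcal N(x-y)\,\mathrm{Im}\,\omega/t\big)}{\pi(x-y)}$$
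plus a term of modulus at most
$$\frac{C\mathcal N}t\int_{\mathcal C}\int_{\omega+i\mathbb R}\exp\Big(\mathcal N\,\mathrm{Re}\big(\phi(w)-\phi(z)\big)+\frac{C|\mathrm{Re}(z-\omega)|}t\Big)\frac{|dw|\,|dz|}{|w-z|}.$$
We show that this term is $o(\mathcal N)$.

Within distance $ct$ of $\omega$ and $\bar\omega$, we have $t\phi''=1+o(1)$, and $\mathcal C$ is asymptotically horizontal. These neighborhoods contribute $O(\mathcal N(\mathcal Nt)^{-1/2})$.

Along $\mathcal C$ we have $d\,\mathrm{Re}\,\phi=t^{-1}(z-t\langle G(z)\rangle-E)\,d\,\mathrm{Re}\,z$. So outside the neighborhoods,
$$\mathrm{Re}(\phi(z)-\phi(\omega))\ge c\,|\mathrm{Re}(z-\omega)|.$$
On the vertical line, with $v=\mathrm{Im}\,w$, we have $\partial_v\mathrm{Re}\,\phi=-v\big(t^{-1}-\langle|H-w|^{-2}\rangle\big)$. The bracket increases with $|v|$ and vanishes at $\omega$. So outside the neighborhoods,
$$\mathrm{Re}(\phi(w)-\phi(\omega))\le-c\,(t+|v|).$$
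The curve $\mathcal C$ has length $O(\mathcal N)$, because its nonreal part is algebraic of degree at most $2\mathcal N$. Also $|w-z|\ge ct$ whenever one of the variables is outside the neighborhoods. The remaining contribution is therefore at most $\mathcal N^Ce^{-c\mathcal Nt}=o(1)$. ∎
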